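\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand\inv{^{-1}}
\newcommand\ldiv{\preccurlyeq_T}
\newcommand\DIV{\mathrm{Div}}
\newcommand\bs{{\boldsymbol s}}
\newcommand\br{{\boldsymbol r}}

\title{Simple dual braids, Bruhat intervals and Mikado braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, case-free proof that the simple elements of a dual braid monoid of spherical type are rational permutation braids, also called Mikado braids. If $c$ is the Coxeter element and $u\leq w\leq uc$ in the Bruhat order, an induction on the length of $u$ shows that the simple dual braid attached to $u\inv w$ is the quotient of the positive lifts of $u$ and $w$. By linear algebra, every divisor of $c$ has this form. In a separate section we show that, for every Coxeter system of finite rank, the dual presentation defines the Artin-Tits group.
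\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the way the simple elements of one Garside structure on a spherical Artin-Tits group are expressed in terms of the other, a question which comes from positivity in Iwahori-Hecke algebras.

Let $W$ be a finite Coxeter group. The simple elements of the \emph{classical braid monoid} are the positive lifts $\sigma(w)$ of the elements $w$ of $W$. Those of the \emph{dual braid monoid} of Bessis \cite{Bessis} are certain lifts $\delta(x)$ of the divisors $x$ of a standard Coxeter element $c$ for the absolute order. Both monoids lie in the Artin-Tits group $B(W)$. Digne and Gobet \cite{DG} discovered that each $\delta(x)$ is a \emph{rational permutation braid}, that is, has the form $\sigma(u)\inv\sigma(w)$. They deduced that its image in the Iwahori-Hecke algebra has a positive Kazhdan-Lusztig expansion.

Their proof uses braid diagrams in types $A_n$ and $B_n$, a direct calculation in the dihedral types and a computer in the exceptional types. Type $D_n$, which they left as a conjecture, was settled by Baumeister and Gobet \cite{BG} with diagrams, and by Licata and Queffelec \cite{LQ}, who treat the simply laced types by means of a categorical action. Gobet \cite{GobSort} then found a formula for $\delta(x)$ based on Reading's bijection \cite{Reading} between $c$-sortable elements and divisors of $c$; one lemma in his proof is checked case by case. Defant and Williams \cite{DW} recently gave a uniform proof, which also goes through the combinatorics of sortable elements.

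Our proof needs none of these tools, nor the lattice property of the divisors of $c$, nor the Hurwitz action. It uses the defining relations of the dual braid monoid and three textbook facts on Coxeter groups, which are recalled in Sections \ref{sec:classical} and \ref{sec:dual}. The whole argument is in Section \ref{sec:main}. We show by induction on the length of $u$ that
$$\delta(a\inv b)=\sigma(a)\inv\sigma(b)\quad\text{whenever}\quad u\leq a\leq b\leq uc$$
in the Bruhat order (Proposition \ref{prop:lift}). For each divisor $x$ of $c$, a choice of chamber gives an element $u$ with $u\leq ux\leq uc$ (Lemma \ref{lem:chamber}). The result follows for all finite Coxeter groups at once (Theorem \ref{thm:main}), and so does positivity (Corollary \ref{cor:positive}).

The link, inside $W$, between the Bruhat intervals $[u,uc]$ and the divisors of $c$ is known. Lemmas \ref{lem:chain} and \ref{lem:chamber}, which we reprove, can be found in the work of Defant, Sherman-Bennett and Williams \cite{DSW}, of Bergeron, Gagnon, Spink and Tewari \cite[Section 7]{BGST} and, for bipartite $c$, of Brady, Delucchi and Watt \cite[Section 3]{BDW}. In \cite{DSW} and \cite{BDW} these intervals serve to triangulate the permutahedron and to compare the classical and dual models of $B(W)$. Our contribution is the direct induction which lifts them to $B(W)$, and its application to the theorem of Digne and Gobet.

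Section \ref{sec:general} is a complement and is not needed for the proof. To regard $\delta(x)$ as an element of $B(W)$ one appeals to an isomorphism which is established in \cite{Bessis} by a case analysis. We give a case-free proof of it, which applies to infinite Coxeter groups as well (Theorem \ref{thm:iso}).

\section{Coxeter groups and the classical braid monoid}\label{sec:classical}

Let $(W,S)$ be a Coxeter system with $S=\{s_1,\dots,s_n\}$, length function $\ell$ and set of reflections $T$. We fix the \emph{standard Coxeter element} $c=s_1\cdots s_n$; the numbering of $S$ is arbitrary. Except in Section \ref{sec:general}, the group $W$ is finite. It need not be irreducible.

\subsection{Roots and Bruhat order}
Let $V$ be the geometric representation of $W$, and let $\alpha_t\in V$ be the positive root attached to $t\in T$. We scale the invariant symmetric form so that $(\alpha_t,\alpha_t)=2$. Thus $t(\gamma)=\gamma-(\alpha_t,\gamma)\alpha_t$. The \emph{Bruhat order} $\leq$ is generated by the relations $w<wt$, where $t\in T$ and $\ell(w)<\ell(wt)$. We use the following facts.
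\begin{itemize}
\item[(F1)] One has $w<wt$ if and only if the root $w(\alpha_t)$ is positive \cite[5.7]{Hum}.
\item[(F2)] Given a reduced expression of $b$, one has $a\leq b$ if and only if one of its subwords is a reduced expression of $a$ \cite[Theorem 2.2.2]{BB}.
\item[(F3)] The element $c$ fixes no nonzero vector of $V$ \cite[3.16]{Hum}.
\end{itemize}
The usual lifting property follows from (F2): for $s\in S$,
\begin{equation}\label{eq:lifting}
a\leq b\ \text{ and }\ sb<b\quad\Longrightarrow\quad\min(a,sa)\leq sb.
\end{equation}
Indeed, take a reduced expression of $b$ which begins with $s$. A reduced subword representing $\min(a,sa)$ cannot use its first letter.

\subsection{Rational permutation braids}
The Artin-Tits group $B(W)$ has one generator $\bs$ for each $s\in S$. Its relations are $\bs\br\bs\cdots=\br\bs\br\cdots$, with $m$ factors on each side, whenever $sr$ has finite order $m$. If $w=r_1\cdots r_k$ is a reduced expression, the braid $\sigma(w)=\br_1\cdots\br_k$ depends only on $w$. These braids are the simple elements of the classical braid monoid. Clearly
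\begin{equation}\label{eq:sigma}
\sigma(w)=\bs\,\sigma(sw)\quad\text{if } s\in S\text{ and } sw<w.
\end{equation}

\begin{definition}
A \emph{rational permutation braid} is an element of $B(W)$ of the form $\sigma(u)\inv\sigma(w)$ with $u,w\in W$.
\end{definition}

In \cite{DG} these braids are introduced as the elements between $\Delta\inv$ and $\Delta$ for left-divisibility, where $\Delta$ is the lift of the longest element of $W$. A braid $\beta=\sigma(u)\inv\sigma(w)$ does lie there: every simple element divides $\Delta$ on both sides, so $\Delta\beta$ and $\beta\inv\Delta$ are positive.

\section{The dual braid monoid}\label{sec:dual}

Let $\ell_T$ be the length function of $W$ with respect to $T$. The \emph{absolute order} is defined by $x\ldiv y$ if $\ell_T(x)+\ell_T(x\inv y)=\ell_T(y)$. We put $\DIV(c)=\{x\in W\mid x\ldiv c\}$.

If $c=t_1\cdots t_k$ with $t_i\in T$, a vector orthogonal to all the $\alpha_{t_i}$ is fixed by $c$. By (F3) these roots span $V$. Hence $\ell_T(c)=n$, and the roots of any factorization of $c$ into $n$ reflections form a basis of $V$. We call such a factorization \emph{reduced}. The elements of $\DIV(c)$ are the prefixes $t_1\cdots t_k$ of the reduced factorizations of $c$. If $x\ldiv y\ldiv c$, then $x\inv y\in\DIV(c)$, because $\ell_T$ is invariant under conjugation.

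\begin{definition}[\cite{Bessis}]
The \emph{dual braid monoid} has generators $\delta(x)$, for $x\in\DIV(c)$, and relations
\begin{equation}\label{eq:dual}
\delta(x)\,\delta(x\inv y)=\delta(y)\quad\text{for } x\ldiv y\ldiv c.
\end{equation}
We write $G_c$ for the group with the same presentation. The elements $\delta(x)$ of $G_c$ are the \emph{simple dual braids}.
\end{definition}

Bessis showed that $\bs\mapsto\delta(s)$ extends to an isomorphism $\iota\colon B(W)\to G_c$. As in \cite{DG}, we identify the two groups by means of $\iota$, so that $\bs=\delta(s)$ for $s\in S$.

\begin{remark}
The bijectivity of $\iota$ serves only to state the results. The next section is a computation in $G_c$ with the elements $\iota(\sigma(w))$, and only uses that $\iota$ is a morphism. Both properties of $\iota$ are reproved in Section \ref{sec:general}.
\end{remark}

\section{Simple dual braids are rational permutation braids}\label{sec:main}

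\subsection{Lifting a Bruhat interval}

\begin{lemma}\label{lem:chain}
Let $u\leq a\leq b\leq uc$. Then $\ell(uc)=\ell(u)+n$, the elements $u\inv a$, $u\inv b$ and $a\inv b$ lie in $\DIV(c)$, and
$$\delta(u\inv a)\,\delta(a\inv b)=\delta(u\inv b).$$
\end{lemma}

\begin{proof}
There is a chain $u<ut_1<\dots<ut_1\cdots t_k=uc$, with $t_i\in T$, which passes through $a$ and $b$. We have
$$n=\ell_T(c)\leq k\leq\ell(uc)-\ell(u)\leq n,$$
so equality holds throughout. Thus $u\inv a$ and $u\inv b$ are prefixes of the same reduced factorization of $c$, and $u\inv a\ldiv u\inv b\ldiv c$. Now apply \eqref{eq:dual}.
\end{proof}

\begin{proposition}\label{prop:lift}
If $u\leq a\leq b\leq uc$, then $\delta(a\inv b)=\sigma(a)\inv\sigma(b)$.
\end{proposition}

\begin{proof}
We use induction on $\ell(u)$. For a given $u$, Lemma \ref{lem:chain} shows that the statement for all pairs $a\leq b$ follows from the special case
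\begin{equation}\label{eq:goal}
\delta(u\inv b)=\sigma(u)\inv\sigma(b)\quad\text{for all $b$ with } u\leq b\leq uc.
\end{equation}

Suppose that $u=e$. By (F2) we have $b=s_{i_1}\cdots s_{i_k}$ with $i_1<\dots<i_k$. Lemma \ref{lem:chain}, applied to consecutive prefixes of this word, gives $\delta(b)=\delta(s_{i_1})\cdots\delta(s_{i_k})=\sigma(b)$.

Suppose that $u\neq e$, and choose $s\in S$ with $su<u$. Then $suc<uc$, since $\ell(suc)\leq\ell(su)+n<\ell(uc)$. There are two cases.
\begin{itemize}
\item If $b<sb$, then $b\leq suc$ by \eqref{eq:lifting}. So $su\leq u\leq b\leq suc$, and \eqref{eq:goal} is the induction hypothesis for $su$ and the pair $u\leq b$.
\item If $sb<b$, two applications of \eqref{eq:lifting} give $su\leq sb\leq suc$. The induction hypothesis and \eqref{eq:sigma} yield
\[\delta(u\inv b)=\delta\bigl((su)\inv sb\bigr)=\sigma(su)\inv\sigma(sb)=\sigma(u)\inv\sigma(b).\qedhere\]
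\end{itemize}
\end{proof}

\subsection{Choosing the interval}

\begin{lemma}\label{lem:chamber}
For every $x\in\DIV(c)$ there exists $u\in W$ such that $u\leq ux\leq uc$.
\end{lemma}

\begin{proof}
Take a reduced factorization $c=t_1\cdots t_n$ having $x$ as a prefix, and put $\gamma_i=t_1\cdots t_{i-1}(\alpha_{t_i})$. The $\gamma_i$ are obtained from the basis $(\alpha_{t_i})$ by a unitriangular matrix, so they form a basis of $V$. Hence there is $q\in V$ with $(q,\gamma_i)=1$ for all $i$. As $W$ is finite, some $u\in W$ sends $q$ into the closed fundamental chamber. Since $(u(q),u(\gamma_i))=1$, every root $u(\gamma_i)$ is positive. By (F1),
\[u<ut_1<ut_1t_2<\dots<ut_1\cdots t_n=uc,\]
and $ux$ is a term of this chain.
\end{proof}

Applying Proposition \ref{prop:lift} with this $u$ and with $a=u$, $b=ux$, we obtain the main result.

\begin{theorem}\label{thm:main}
Let $(W,S)$ be a finite Coxeter system and $c$ a standard Coxeter element. Every simple dual braid is a rational permutation braid. More precisely, for each $x\in\DIV(c)$ there is $u\in W$ with $u\leq ux\leq uc$, and for any such $u$ one has
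$$\delta(x)=\sigma(u)\inv\sigma(ux).$$
\end{theorem}

This covers Theorems 5.12, 6.6 and 7.1 of \cite{DG}, as well as Conjecture 8.7 there. The fraction obtained has its denominator below its numerator in the Bruhat order, a property shown in \cite[Proposition 5.13]{DG} for the linear Coxeter element of type $A_n$.

\begin{example}\label{ex:A2}
In type $A_2$, let $c=s_1s_2$ and $x=s_2s_1s_2$. We may take $u=s_2$, since $s_2<s_1s_2<s_2s_1s_2$. This gives $\delta(x)=\bs_2\inv\bs_1\bs_2$. In the induction, $s=s_2$ and we are in the first case: the pair $s_2<s_1s_2$ already lies between $e$ and $c$.
\end{example}

\begin{remark}
In types $A_n$ and $B_n$ the topological form of the theorem is read off from the fraction, as observed in \cite{DG}. In type $A_n$, draw $\sigma(u)\inv$ followed by $\sigma(ux)$, and number the strands by their position at the level where the two diagrams meet. In each half, two strands cross at most once and all crossings have the same sign. With the conventions of \cite{DG}, the strand with the larger number is therefore on top at every crossing. So the strands can be lifted off one at a time, which is the Mikado property. In type $B_n$, viewed as symmetric braids on $2n$ strands, the same picture applies. The symmetry reverses the numbering, so the top and bottom strands can be removed as a symmetric pair.
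\end{remark}

\section{Positivity in the Iwahori-Hecke algebra}\label{sec:positivity}

Let $H(W)$ be the quotient of the group algebra of $B(W)$ over $\mathbb Z[v,v\inv]$ by the relations $\bs^2=(v^{-2}-1)\bs+v^{-2}$. Let $T_w$ be the image of $\sigma(w)$, and let $\{C_w\}_{w\in W}$ be the Kazhdan-Lusztig basis of \cite{KL}, with the conventions of \cite[Section 8.1]{DG}. The next theorem is due to Dyer and Lehrer \cite[Corollary 2.9]{DL} for Weyl groups. For the other finite groups it rests on \cite{EW}; see \cite{GobTw}.

\begin{theorem}\label{thm:DL}
For all $y,z\in W$, the coefficients of $T_y\inv T_z$ in the basis $\{C_w\}$ belong to $\mathbb N[v,v\inv]$.
\end{theorem}

\begin{corollary}\label{cor:positive}
For every finite Coxeter system, every standard Coxeter element $c$ and every $x\in\DIV(c)$, the image of $\delta(x)$ in $H(W)$ lies in $\sum_{w\in W}\mathbb N[v,v\inv]\,C_w$.
\end{corollary}

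\begin{proof}
By Theorem \ref{thm:main} this image is $T_u\inv T_{ux}$ for some $u\in W$.
\end{proof}

\section{The dual presentation in arbitrary type}\label{sec:general}

From now on $W$ may be infinite. One still has $\ell_T(c)=n$ \cite[Lemma 1.2]{BDSW}, and $G_c$ is defined as before. We show that $\iota$ is an isomorphism. This is known for several families, among them the finite and universal Coxeter groups \cite{Bessis,BessisFree}, the affine ones \cite{MS}, those of rank three \cite{DPS} and those of XL type \cite{OBrien}. We do not know of an earlier proof in general. The idea is to keep the inequalities in the proof of Lemma \ref{lem:chamber}, but to work with a linear form instead of a chamber.

\subsection{Reduced factorizations}

We begin with a standard verification.

\begin{lemma}\label{lem:iota}
The map $\bs\mapsto\delta(s)$ extends to a morphism $\iota\colon B(W)\to G_c$.
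\end{lemma}

\begin{proof}
Deleting a letter from a word multiplies its value by a reflection, so all subwords of $s_1\cdots s_n$ lie in $\DIV(c)$. Let $s=s_i$ and $r=s_j$ with $i<j$, and assume that $sr$ has finite order $m$. Put $p_k=(sr)^ks\in T$. Then $p_0=s$, $p_{-1}=p_{m-1}=r$ and $p_kp_{k-1}=sr$. Hence $d=\delta(sr)$ equals $\delta(p_k)\delta(p_{k-1})$ for all $k$, which gives $d\,\delta(p_k)=\delta(p_{k+2})\,d$. If $m=2l$ we get $d^l\delta(r)=\delta(r)d^l$, and if $m=2l+1$ we get $d^l\delta(s)=\delta(r)d^l$. As $d=\delta(s)\delta(r)$, this is the braid relation in both cases.
\end{proof}

A \emph{Hurwitz move} replaces two consecutive factors $(t,t')$ of a factorization by $(tt't,t)$. The following theorem has a case-free proof.

\begin{theorem}[{\cite[Theorem 1.4]{IS}, \cite[Theorem 1.3]{BDSW}}]\label{thm:hurwitz}
Every reduced factorization of $c$ is obtained from $(s_1,\dots,s_n)$ by Hurwitz moves and their inverses.
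\end{theorem}

Let $E$ be the \emph{Euler form} of $c$. This is the bilinear form on $V$ whose value at the pair $\alpha_{s_i},\alpha_{s_j}$ is $(\alpha_{s_i},\alpha_{s_j})$ if $i<j$, is $1$ if $i=j$, and is $0$ if $i>j$. We have $E(\alpha,\gamma)+E(\gamma,\alpha)=(\alpha,\gamma)$. For $t\in T$, the linear form $f_t=E(\alpha_t,\cdot)$ therefore satisfies
\begin{equation}\label{eq:euler}
f_t(\alpha_t)=1\qquad\text{and}\qquad f_t\circ t=-E(\cdot,\alpha_t).
\end{equation}
The next lemma is a computation familiar from the theory of exceptional sequences; see \cite{IS}, and \cite[Section 2.2]{BDW} for finite $W$.

\begin{lemma}\label{lem:dualbasis}
Let $c=t_1\cdots t_n$ be a reduced factorization. Put $x_i=t_1\cdots t_i$ and $\gamma_i=x_{i-1}(\alpha_{t_i})$. Then $f_{t_i}\circ x_{i-1}=f_{t_i}$, and $(f_{t_i})$ and $(\gamma_i)$ are dual bases of $V^*$ and $V$.
\end{lemma}

\begin{proof}
We claim that $E(\alpha_{t_i},\alpha_{t_j})=0$ for $i>j$. This holds for $(s_1,\dots,s_n)$. A Hurwitz move does not change the span of the two roots involved, and $E(\alpha_t,\alpha_{tt't})=\pm E(\alpha_{t'},\alpha_t)$ by \eqref{eq:euler}. So the claim holds after a move if and only if it holds before, and it follows from Theorem \ref{thm:hurwitz}.

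For $j<i$ the form $f_{t_i}$ thus vanishes on $\alpha_{t_j}$ and is fixed by $t_j$. This gives $f_{t_i}\circ x_{i-1}=f_{t_i}$, as well as $f_{t_i}(\gamma_j)=0$ for $j<i$ and $f_{t_i}(\gamma_i)=1$. For $j>i$, the form $f_{t_i}\circ x_i=-E(\cdot,\alpha_{t_i})$ vanishes on the span of $\alpha_{t_{i+1}},\dots,\alpha_{t_n}$, which contains $x_i\inv(\gamma_j)$. Hence $f_{t_i}(\gamma_j)=0$.
\end{proof}

\subsection{Signed lifts}
Call $f\in V^*$ \emph{generic} if it vanishes on no root. The set of roots is countable, so generic forms are dense. For $f$ generic and a word $r_1\cdots r_k$ in $S$, put
$$L_f(r_1\cdots r_k)=\br_1^{\varepsilon_1}\cdots\br_k^{\varepsilon_k}\in B(W),\qquad \varepsilon_j=\operatorname{sign} f\bigl(r_1\cdots r_{j-1}(\alpha_{r_j})\bigr).$$
For any two words $y$ and $z$ we have
\begin{equation}\label{eq:cocycle}
L_f(yz)=L_f(y)\,L_{f\circ y}(z).
\end{equation}
These lifts and the next lemma are a special case of a construction of Dyer \cite[Section 9]{Dyer}, which is used to define Mikado braids in infinite type; see also \cite{GobTw}.

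\begin{lemma}
The braid $L_f(y)$ depends only on $f$ and on the element of $W$ represented by $y$.
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle} it suffices to check the defining relations of $W$, for all generic $f$. Clearly $L_f(ss)=1$. Consider a braid relation $srs\cdots=rsr\cdots$ of length $m$. The roots met along its two sides are the positive roots of $\langle s,r\rangle$, in the two opposite angular orders. So the signs change at most once. After exchanging $s$ and $r$ if necessary, the first $k$ signs on the left and the last $k$ signs on the right are positive, and the others are negative, for some $0\leq k\leq m$. The two lifts are then $PQ\inv$ and $Q'^{-1}P'$, where $P,P'$ are positive words of length $k$ and $Q,Q'$ are positive words of length $m-k$. Both $Q'P$ and $P'Q$ are alternating words of length $m$ in $\bs$ and $\br$, so they are equal in $B(W)$.
\end{proof}

\subsection{The inverse morphism}
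For each $t\in T$ fix a reduced expression $t=r_1\cdots r_k$. The roots $\rho_j=r_1\cdots r_{j-1}(\alpha_{r_j})$ list, without repetition, the set $N(t)$ of positive roots made negative by $t$ \cite[5.6]{Hum}. Define
$$\lambda(t)=\br_1^{\varepsilon_1}\cdots\br_k^{\varepsilon_k},\qquad
\varepsilon_j=\begin{cases}1&\text{if } f_t(\rho_j)>0,\\ -1&\text{if } f_t(\rho_j)\leq 0.\end{cases}$$

\begin{proposition}\label{prop:lambda}
Keep the notation of Lemma \ref{lem:dualbasis}, and let $K$ be the nonempty open convex cone of the forms $f\in V^*$ which are positive on $\gamma_1,\dots,\gamma_n$. For every generic $f\in K$ one has $L_f(c)=\sigma(c)$ and
$$L_f(x_i)=\lambda(t_1)\cdots\lambda(t_i)\quad\text{for } 0\leq i\leq n.$$
\end{proposition}

\begin{proof}
Let $\deg\colon B(W)\to\mathbb Z$ be the exponent sum. For $t\in T$, the map $\rho\mapsto\rho'=-t(\rho)$ is an involution of $N(t)$ whose only fixed point is $\alpha_t$, and $\rho+\rho'$ is a positive multiple of $\alpha_t$. So a form $g$ with $g(\alpha_t)>0$ is positive on at least one of $\rho$ and $\rho'$. If $g$ is also generic, it follows that $\deg L_g(t)\geq1$, with equality exactly when $g$ takes opposite signs on each pair $\rho\neq\rho'$.

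Let $f\in K$ be generic. The above applies to $t_i$ and $g=f\circ x_{i-1}$, so \eqref{eq:cocycle} gives
$$n\geq\deg L_f(s_1\cdots s_n)=\sum_{i=1}^n\deg L_{f\circ x_{i-1}}(t_i)\geq n.$$
Therefore $L_f(c)=\sigma(c)$, and $f\circ x_{i-1}$ takes opposite signs on each pair $\rho\neq\rho'$ in $N(t_i)$.

Fix $i$ and such a pair. The function $f\mapsto f(x_{i-1}(\rho))$ has no zero in $K$. Indeed, at a zero we would have $f(x_{i-1}(\rho'))>0$, and some nearby generic form in $K$ would be positive on both $x_{i-1}(\rho)$ and $x_{i-1}(\rho')$. So this function has constant sign on $K$. By Lemma \ref{lem:dualbasis}, the form $f_{t_i}$ lies in the closure of $K$, and there the function takes the value $f_{t_i}(\rho)$. If $f_{t_i}(\rho)>0$, the sign is thus positive. If $f_{t_i}(\rho)\leq0$, then $f_{t_i}(\rho')>0$, so the sign is positive for $\rho'$ and negative for $\rho$.

On the remaining root $\alpha_{t_i}$, both $f\circ x_{i-1}$ and $f_{t_i}$ are positive. Hence $L_{f\circ x_{i-1}}(t_i)=\lambda(t_i)$, and \eqref{eq:cocycle} completes the proof.
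\end{proof}

\begin{theorem}\label{thm:iso}
Let $(W,S)$ be a Coxeter system of finite rank and $c$ a standard Coxeter element. Then $\iota\colon B(W)\to G_c$ is an isomorphism. Moreover, for each $x\in\DIV(c)$ there is a generic form $f$ such that $\iota\inv(\delta(x))=L_f(x)$.
\end{theorem}

\begin{proof}
Let $x\in\DIV(c)$. Write $x=t_1\cdots t_k$ with $t_i\in T$ and $k=\ell_T(x)$, and put $\psi(\delta(x))=\lambda(t_1)\cdots\lambda(t_k)$. This does not depend on the chosen factorization of $x$. Indeed, if we fix a factorization $x\inv c=t_{k+1}\cdots t_n$ into reflections, Proposition \ref{prop:lambda} shows that the product equals $\sigma(c)\bigl(\lambda(t_{k+1})\cdots\lambda(t_n)\bigr)\inv$. Concatenating factorizations, we see that $\psi$ respects the relations \eqref{eq:dual}. It thus defines a morphism $G_c\to B(W)$. Since $\lambda(s)=\bs$ for $s\in S$, the map $\psi\circ\iota$ is the identity.

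If $t,t'$ are consecutive factors in a reduced factorization of $c$, then \eqref{eq:dual} gives $\delta(t)\delta(t')=\delta(tt't)\delta(t)$. By Theorem \ref{thm:hurwitz}, the image of $\iota$ therefore contains $\delta(t)$ for every reflection $t\in\DIV(c)$. These elements generate $G_c$, so $\iota$ is onto and $\psi=\iota\inv$. The last assertion follows from Proposition \ref{prop:lambda}.
\end{proof}

\end{document}
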